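\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\wt}{\widetilde}

\title[Lagrangian subvarieties in K3$^{[5]}$-type]{Lagrangian subvarieties of manifolds of K3$^{[5]}$-type with associated O'Grady tenfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

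\begin{document}

\begin{abstract}
We show that polarized hyperk\"ahler tenfolds of K3$^{[5]}$-type contain Lagrangian subvarieties for asymptotically half of all degrees, both in divisibility $1$ and in divisibility $2$. In infinitely many degrees they are covered by Lagrangian subvarieties, as O'Grady's conjecture predicts. The subvarieties come from a symplectic correspondence with a tenfold of OG10-type.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a projective hyperk\"ahler manifold of dimension $2n$ with symplectic form $\sigma$. A possibly singular subvariety of $X$ is \emph{isotropic} if $\sigma$ vanishes on its smooth locus, and \emph{Lagrangian} if in addition it has dimension $n$. Two conjectures predict that Lagrangian subvarieties always exist. Voisin expects $X$ to contain one whose points are all rationally equivalent \cite{Voi16}. A conjecture usually attributed to O'Grady asserts that Lagrangian subvarieties cover $X$; see \cite{Voi22, AC22}. Even existence is open. The essential case is Picard rank one, from which the others follow by specialization.

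For K3$^{[2]}$-type, ruled surfaces inside the uniruled divisors of \cite{CMP24} give examples. In higher dimension, Lagrangian subvarieties are known on moduli spaces of sheaves on K3 surfaces \cite{Voi16, SYZ20} and on manifolds with a Lagrangian fibration, but these have Picard rank at least two. In Picard rank one, the examples are fixed loci of antisymplectic involutions \cite{FMOS22} or come from cubic and Gushel--Mukai fourfolds \cite{Voi92, FGLZ, LLPZ}; see also the survey \cite{BMS26}. For fixed $n\ge3$, these constructions reach only finitely many of the moduli spaces of polarized manifolds of K3$^{[n]}$-type.

We treat a positive proportion of these moduli spaces when $n=5$. Polarizations $h$ are primitive, of square $2d$. Their divisibility $\gamma$, the positive generator of $(h,H^2(X,\bZ))$, divides $8$. The value $\gamma=1$ occurs for every $d$, and $\gamma=2$ occurs exactly when $4\mid d$.

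\begin{theorem}\label{main1}
There is an integer $d_0$ with the following property. Let $(X,h)$ be a polarized manifold of K3$^{[5]}$-type with $d\ge d_0$. Suppose that $\gamma=1$ and $d$ is odd, or that $\gamma=2$ and $8\mid d$. Then:
\begin{enumerate}
\item $X$ contains a Lagrangian subvariety, and
\item if $3d$ is a square, then $X$ is covered by Lagrangian subvarieties.
\end{enumerate}
\end{theorem}

Part (2) proves O'Grady's conjecture for infinitely many locally complete families in one deformation class. We do not settle either conjecture in general. In particular, we do not treat the remaining degrees, and we do not show that our subvarieties are constant cycle subvarieties.

The subvarieties are first found on a manifold of another deformation type, where the Picard rank is two. The link is the following.

\begin{theorem}\label{main2}
Let $(X,h)$ be as in Theorem~\ref{main1} and very general. Then there are a projective manifold $X'$ of OG10-type and a ten-dimensional subvariety of $X\times X'$, dominating both factors, on which suitably scaled symplectic forms of $X$ and $X'$ agree.
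\end{theorem}

We realize $X$ and $X'$ birationally as fixed components of an involution on a singular symplectic variety of dimension $52$, and we join them by invariant rational curves. The involution is a deformation of the one used in \cite{MT07, ASF15} to define relative Prym varieties. The two components specialize to the pair of Lagrangian fibrations compared in \cite{dCRS21}. Building a reducible rational curve on a special fiber and then deforming it goes back to Mori--Mukai \cite{MM83}, and the dimension count we use is that of \cite{Ran95, CMP24}.

\subsection*{Outline}
Section~\ref{sec:prelim} collects background. In Section~\ref{sec:fixed}, we identify the two fixed components. In Section~\ref{sec:curves}, we construct and deform the invariant rational curves. In Section~\ref{sec:lag}, we compute the degrees that arise and prove Theorems~\ref{main1} and~\ref{main2}.

\section{Preliminaries}\label{sec:prelim}

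We work over $\bC$. We write $(\,,\,)$ for the Beauville--Bogomolov form, and use it to regard curve classes as elements of $H^2(-,\bQ)$.

\subsection{Lagrangian subvarieties}
An effective $m$-cycle $\Lambda$ has isotropic components if and only if $\int_\Lambda\sigma\bar\sigma\kappa^{m-2}=0$ for a K\"ahler class $\kappa$. Every subvariety of an isotropic subvariety is isotropic, as one sees on a resolution.

\begin{lemma}\label{lem:spread}
Fix $d$ and $\gamma\in\{1,2\}$. If the very general fiber of a local universal family of polarized manifolds of K3$^{[5]}$-type with these invariants contains, or is covered by, Lagrangian subvarieties, then the same holds for every such polarized manifold.
\end{lemma}
\begin{proof}
The moduli space is irreducible \cite{Apo14}, so all its members occur in one smooth projective family over an irreducible base. Isotropy is a closed condition, so Lagrangian cycles in the fibers are parametrized by countably many varieties proper over the base. By Baire's theorem one of these dominates the base, and in the second case we may choose it so that its cycles dominate the total space. Properness gives surjectivity.
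\end{proof}

\subsection{Symplectic varieties}
A \emph{symplectic variety} is a normal variety with a symplectic form on its smooth locus that extends holomorphically to a resolution.

\begin{theorem}[\cite{Kal06}]\label{thm:kaledin}
A symplectic variety is a finite union of smooth symplectic leaves, along which local Hamiltonian flows act locally transitively. The normalization of the closure of a leaf is a symplectic variety. A projective crepant resolution is semismall.
\end{theorem}

\begin{theorem}[\cite{Nam06, GLR13, BL21}]\label{thm:resolve}
A projective symplectic variety birational to a hyperk\"ahler manifold has a crepant resolution by a projective hyperk\"ahler manifold. This resolution extends to a simultaneous resolution of any small locally trivial deformation.
\end{theorem}

We identify the second cohomology groups of birational hyperk\"ahler manifolds in the usual way.

\subsection{Sheaves on a double plane}
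Fix an integer $c\ge100$ and a K3 surface $S$ with
\[
\Pic(S)=\bZ H\oplus\bZ\xi,\qquad H^2=2,\quad H\cdot\xi=1,\quad \xi^2=-2c,
\]
and $H$ nef. The complement of $H$ in $\Pic(S)$ is generated by $\zeta=2\xi-H$, of square $-8c-2$. If $x$ is the class of an irreducible curve with $x\cdot H\le10$, then $2x-(x\cdot H)H$ has square at least $-208$, so it vanishes. Thus every curve of degree at most $10$ has class in $\bZ H$. It follows that $|H|$ defines a double cover $S\to\bP^2$ with smooth branch curve. Let $\iota$ be the covering involution and $R\in|3H|$ the ramification curve.

For $u=(0,mH,\chi)$ with $1\le m\le5$ and $\chi\neq0$, let $M(u)\to|mH|$ be the moduli space of $H$-semistable sheaves, with its Lagrangian fibration by supports. The polarization is generic by the previous paragraph. We use
\[
Z=M(0,5H,-25),\qquad M_1=M(0,2H,-3),\qquad M_0=M(0,2H,-4).
\]
They compactify the relative Picard varieties of degrees $0$, $1$ and $0$ respectively. All three are symplectic varieties with smooth locus the stable locus \cite{KLS06, PR23}, and $M_1$ is a manifold of K3$^{[5]}$-type.

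There is a Hodge isometry $u^\perp\cong H^2(M(u),\bZ)$ \cite{PR13, PR24}. For a family $\mathcal E$ of stable sheaves over a base $P$, the pullback of $a\in u^\perp$ is the Mukai pairing of $a$ with the K\"unneth component of $v(\mathcal E)$ in $H^2(P)\otimes H^*(S)$. If $P=\bP^1$, the class of the curve is therefore the orthogonal projection of $v(R\mathrm{pr}_{S*}\mathcal E)$ to $u^\perp_\bQ$.

Put $b=\frac{\chi}{2m}H$. We write elements of $u^\perp_\bQ$ as
\begin{equation}\label{eq:coord}
[r,y,t]:=e^b(r,y,t)=(r,\;y+rb,\;t+rb^2/2),\qquad y\in H^\perp\subset H^2(S,\bQ).
\end{equation}
This class has square $y^2-2rt$. The pullback of the hyperplane class of $|mH|$ is $f=[0,0,-1]$, and $(f,[r,y,t])=r$.

\subsection{The O'Grady tenfold}
Blowing up the singular locus of $M_0$ gives a manifold $\wt M_0$ of OG10-type \cite{LS06}, with exceptional divisor $\Sigma$. By \cite{Rap08, PR13}, $\Sigma$ has square $-6$ and is orthogonal to $u^\perp$. The lattice $H^2(\wt M_0,\bZ)$ consists of the classes $a+\frac k2\Sigma$, where $a\in(u^\perp)^*$ and the integer $k$ is even exactly when $a\in u^\perp$.

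\begin{theorem}[\cite{MO22}]\label{thm:MO}
Let $X'$ be a projective manifold of OG10-type.
\begin{enumerate}
\item The ample cone is a chamber of the positive cone for the walls orthogonal to primitive algebraic classes of square $-2$ or $-4$, or of square $-6$ or $-24$ and divisibility $3$. Prime exceptional divisors are proportional to such classes of square $-2$ or $-6$.
\item If $\NS(X')$ contains a nonzero class of square zero, then a birational model of $X'$ has a Lagrangian fibration.
\end{enumerate}
\end{theorem}

\section{Two fixed components of an involution}\label{sec:fixed}

As in \cite{MT07, ASF15}, the formula
\[
\delta(F)=\iota^*\mathcal{E}xt^1(F,\cO_S(-5H))
\]
defines an involution of $Z$. It sends a line bundle $L$ on a curve in $|5H|$ to $\iota^*L^{-1}$. Taking $\mathcal{E}xt^1(-,\cO_S(-5H))$ changes the K\"unneth component $w$ of a family into $e^{-5H}w^\vee$, so it acts on $H^2(Z)$ by $[r,y,t]\mapsto[r,-y,t]$. So does $\iota^*$. Hence $\delta$ acts trivially on $H^2(Z)$, and in particular it is symplectic.

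Let $\mathcal Z\to\Def$ be the universal locally trivial deformation of $Z$. By \cite{BL22}, the period map identifies $\Def$ with an open subset of the $21$-dimensional period quadric, and a fiber $Z_t$ is projective if it has a rational Hodge class of positive square. It follows that $\delta$ extends to $\mathcal Z$ and acts trivially on $\Def$.

\subsection{The components}
Let $C\in|2H|$ be a smooth curve. It is hyperelliptic of genus $5$ and meets $R$ transversally in its $12$ Weierstrass points. For a line bundle $L$ on $C$, the bundle $L\otimes\iota^*L^{-1}$ is canonically trivialized at these points. Gluing it to $\cO_R$ gives a line bundle $j(L)$ of bidegree $(0,0)$ on $R\cup C$. It is stable and fixed by $\delta$.

The map $j$ is injective on $\Pic^m(C)$. Indeed, if $j(L)$ is trivial and $\deg L=0$, then there is an isomorphism $L\cong\iota^*L$ equal to the identity at all fixed points. So $L$ descends to $\bP^1$ and is trivial.

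At $j(L)$, the tangent space of $Z$ is an extension of $T_{R+C}|5H|$ by its dual. The invariant part of $T_{R+C}|5H|$ is tangent to $R+|2H|\cong\bP^5$, so the fixed locus has dimension $10$ there. Letting $C$ vary, $j$ therefore maps open subsets of $M_1$ and $M_0$ isomorphically onto open subsets of the fixed locus.

\begin{definition}
Let $V$ and $Y$ be the normalizations of the components of $Z^\delta$ obtained from $M_1$ and $M_0$, respectively.
\end{definition}

\begin{lemma}\label{lem:components}
The varieties $V$ and $Y$ have crepant resolutions $\wt V$ and $\wt Y$. These extend to families $\wt V_t$ and $\wt Y_t$ of hyperk\"ahler manifolds over $\Def$, of types K3$^{[5]}$ and OG10, which resolve normalized components $V_t$ and $Y_t$ of $Z_t^\delta$.
\end{lemma}
\begin{proof}
The fixed locus in each leaf of $Z$ is a symplectic submanifold. Flows of $\delta$-invariant Hamiltonians are locally transitive on it and preserve each irreducible component of $Z^\delta$. Hence a component is a union of such even-dimensional manifolds, and our two components meet the singular locus of $Z$ in codimension at least two. The restricted form extends to a resolution because the form on $Z$ does. So $V$ and $Y$ are symplectic varieties.

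Vector fields on $\Def$ lift locally to $\mathcal Z$, and the lifts can be averaged over $\delta$. Their flows show that $\mathcal Z^\delta$ and its normalization are locally trivial over $\Def$. Now apply Theorem~\ref{thm:resolve}.
\end{proof}

Write $\varphi_V$ and $\varphi_Y$ for the pullback maps from $H^2(Z,\bQ)$ to $H^2(M_1,\bQ)$ and $H^2(\wt M_0,\bQ)$.

\begin{lemma}\label{lem:restrict}
Both maps send $f$ to $f$ and multiply the quadratic form by $4$. Moreover, for a fixed choice of sign,
\[
\varphi_V[r,e\zeta,t]=[4r,\pm2e\zeta,t].
\]
\end{lemma}
\begin{proof}
The subspace $R+|2H|$ is linear in $|5H|$, which gives the claim about $f$. Each map sends the period of $Z_t$ to a class of square zero for all $t\in\Def$, so it scales the form by a constant.

Let $\theta$ be the principal polarization of $\Pic^m(C)$. The K\"unneth component of a normalized Poincar\'e bundle is $\theta\otimes f$. Since $\iota$ acts by $-1$ on $H^1(C)$, that of the family $j(L)$ is $4\theta\otimes f$. Thus $(\varphi(a),f)=4(a,f)$ for both maps, and the constant is $4$.

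Finally, $j$ commutes with $\iota^*$. So $\varphi_V$ preserves the plane $y=0$, where it is determined by the facts just proved. It also preserves the line of anti-invariant Hodge classes, which is spanned by $[0,\zeta,0]$.
\end{proof}

\subsection{The O'Grady component}
Set $\rho=2\Sigma-3f$, a primitive class of square $-24$ and divisibility $3$.

\begin{proposition}\label{prop:rho}
The image of $\varphi_Y$ is $\rho^\perp$, and the birational map $g:\wt M_0\dashrightarrow Y$ is a small contraction.
\end{proposition}
\begin{proof}
Let $\lambda=\varphi_Y(a)$ with $a$ ample. The reducible curves form a cubic hypersurface in $|2H|$. On a general one $C_1\cup C_2$, the stable sheaves in $M_0$ are the line bundles of bidegree $(0,0)$, and those of bidegree $(1,-1)$ are strictly semistable. So exactly two prime divisors of $\wt M_0$ dominate the cubic: $\Sigma$, and the closure $\Delta$ of the stable locus. The latter occurs with multiplicity one.

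On an \'etale neighborhood of $C_1\cup C_2$, choose general sections $p_i$ of the universal curve passing through $C_i$. Translation by $p_1-p_2$ is a birational self-map of a relative minimal model, so it is an isomorphism in codimension one. It takes $\Delta$ to $\Sigma$. Hence $\Sigma$ also occurs with multiplicity one, and $\Sigma+\Delta=3f$.

Under $j$, this translation becomes the tensor product with $\cO(p_1-\iota p_1-p_2+\iota p_2)$. This bundle has multidegree zero, so it belongs to a connected group acting on the fiber of $Z$ over $R+C_1+C_2$. Therefore $\lambda$ has the same degree on the general fibers of the strict transforms of $\Sigma$ and $\Delta$ in $\wt Y$. By the Fujiki relation, $\int f^4\lambda^5D$ is a fixed nonzero multiple of $(f,\lambda)^4(\lambda,D)$ whenever $(f,D)=0$. We obtain $(\lambda,\Sigma)=(\lambda,\Delta)$, that is,
\begin{equation}\label{eq:lambda}
(\lambda,\Sigma)=\tfrac32(\lambda,f).
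\end{equation}
So the images of algebraic classes are orthogonal to $\rho$, as are those of transcendental classes. The first claim follows by comparing dimensions.

Now let $\kappa$ be ample on $\wt M_0$. Suppose a wall $w^\perp$ contains a point $x$ of the segment from $\kappa+nf$ to $\lambda+nf$. The Cauchy--Schwarz inequality in $x^\perp$ gives $(w,f)^2\le24(x,f)^2/x^2$, so $(w,f)=0$ if $n\gg0$. Since $c$ is large, $w\in\bZ\Sigma+\bZ f$. By Theorem~\ref{thm:MO}, $w$ is, up to sign, $\Sigma-3if$ with $i\in\bZ$ or $2\Sigma-3if$ with $i$ odd. Along the segment we have $0<(x,\Sigma)<3(x,f)$, which leaves only $w=\pm\rho$. This wall meets the segment at its endpoint. Hence $\lambda+nf$ is nef on $\wt M_0$. It comes from an ample class on $Y$, so $g$ is a morphism by the basepoint-free theorem. Contracted curves are proportional to $\rho$, so $g$ is small by Theorem~\ref{thm:MO}.
\end{proof}

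From now on we take $\wt Y=\wt M_0$.

\begin{proposition}\label{prop:seed}
If $t\in\Def$ is close to $0$ and $Z_t$ is projective, then $\wt Y_t$ contains a Lagrangian subvariety.
\end{proposition}
\begin{proof}
Let $E\subset\wt M_0$ be the closure of the locus of stable bundles of rank $2$ and degree $-2$ on smooth curves in $|H|$. These curves have genus $2$. The determinant gives a rational map from $E$ to the K3$^{[2]}$-type fourfold $M(0,H,-3)$. By \cite{NR69}, the semistable bundles with given determinant form a $\bP^3$, whose hyperplane class is the theta class, and the strictly semistable ones form a quartic surface.

The class $[r,y,t]$ restricts to $r$ times the theta class. So the strict transform $\ell$ of a general line has class $f-\frac\mu6\Sigma$, where $\mu=(\ell,\Sigma)\ge4$. Nefness and \eqref{eq:lambda} give $0\le(\lambda,\ell)=(1-\frac\mu4)(\lambda,f)$. Hence $\mu=4$, and $g$ contracts these threefolds.

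Let $E^\nu\to W\to Y$ be the Stein factorization of the map from the normalization of $E$. As $\dim E=7$, semismallness gives $\dim W=4$. The general fiber of $E^\nu\to W$ is irreducible, so $W$ is birational to $M(0,H,-3)$. Hamiltonian flows on $Y$ lift to $\wt Y$, so $g$ is locally a product along each leaf. By semismallness again, $g(E)$ is the closure of a leaf, and $E$ is a component of the locus of fibers of dimension at least $3$. Thus $W\to g(E)$ is \'etale over this leaf, whose boundary has codimension at least two. By Theorem~\ref{thm:kaledin}, $W$ is a symplectic variety.

Since $g$ is small, vector fields that locally trivialize the family $Y_t$ lift to the family $\wt Y_t$. So $E$ and $W$ extend to locally trivial families $E_t$ and $W_t$. By Theorem~\ref{thm:resolve}, $W_t$ has a resolution of K3$^{[2]}$-type, which is projective when $Z_t$ is. By \cite{CMP24}, this resolution has an ample divisor with uniruled components. One of them is not contracted in $W_t$, and we choose a uniruled surface through a general point of it. The preimage of this surface in $E_t^\nu$ has a dominating component of dimension at least $5$. The symplectic class of $\wt Y_t$ comes from $Z_t$, and it vanishes on a resolution of the surface. So the image of this component in $\wt Y_t$ is isotropic, and hence Lagrangian.
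\end{proof}

\section{Invariant rational curves}\label{sec:curves}

We join $Y$ to $V$ by combs of rational curves in the smooth locus of $Z$. The handle supplies the two endpoints, and the teeth adjust the homology class.

Fix a smooth $C\in|2H|$ and a node $p$ of $\Gamma=R\cup C$. Let $G$ be the generalized Jacobian of $\Gamma$, of dimension $26$. Let $G_p\cong\bC^*$ be the subgroup that changes the gluing at $p$, and put $J=j(\Pic^0(C))\subset G$.

\subsection{The handle}
For $z\in J$, let $A_z\subset Z$ be the closure of $G_p\cdot z$.

\begin{lemma}\label{lem:handle}
The curve $A=A_z$ is a smooth rational curve of class $f$ in the smooth locus of $Z$, and $h^1(T_Z|_A)\le1$. It is $\delta$-invariant. If $z=j(L)$, its fixed points are $j(L)$ and $j(L(p))$.
\end{lemma}
\begin{proof}
Let $\nu$ be the partial normalization of $\Gamma$ at $p$. The kernels of the surjections $\nu_*\nu^*j(L)\to\bC_p$ form a family over $\bP^1$, of class $f$. Over $\bC^*$ it is the orbit of $z$. At $0$ and $\infty$ we get pushforwards of line bundles of bidegrees $(-1,0)$ and $(0,-1)$. In all cases, subsheaves supported on $R$ have $\chi\le-20$ and those supported on $C$ have $\chi\le-15$, so the sheaves are stable. They are pairwise distinct. At either end, the first Fitting ideal of the family, as a sheaf on $\Gamma\times\bP^1$, contains a local parameter of $\bP^1$. So the family is nontrivial to first order there, and $\bP^1\to Z$ is an embedding.

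The group $G$ acts on the fiber of $Z$ over $\Gamma$. Its stabilizers along $A$ are trivial, except at the two ends, where they equal $G_p$. At the ends, $G_p$ acts trivially on the tangent space to the orbit and nontrivially on $T_A$. Thus $\mathrm{Lie}(G/G_p)\otimes\cO_A$ is a subbundle of the normal bundle. Its preimage in $T_Z|_A$ is a Lagrangian subbundle $\cO(2)\oplus\cO^{25}$. The quotient is then $\cO(-2)\oplus\cO^{25}$, which gives the bound on $h^1$.

The involution acts on $G_p$ by inversion, so the fixed points are $z$ and $(-1)\cdot z$. The natural isomorphism $\cO_C(p)\cong\iota^*\cO_C(p)$ is $-1$ at $p$ and $+1$ at the other Weierstrass points. Hence $(-1)\cdot z=j(L(p))$.
\end{proof}

\subsection{The teeth}
Lines in $|5H|$ through $\Gamma$ correspond to canonical divisors on $\Gamma$. Call such a line \emph{good} if it has $50$ distinct base points and all its members other than $\Gamma$ are integral. Nonintegral curves have codimension at least two in $|5H|$, so a general line is good.

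The base points of a good line span a hyperplane in the canonical space $\bP^{25}$, so we can choose $25$ of them that are independent. At most $20$ of these lie on $R$ and at most $15$ on $C$. Fix the resulting distribution, listing the points on $R$ first. Let $U$ be the set of independent tuples $q=(q_1,\dots,q_{25})$ with this distribution which lie in the base locus of a good line $\ell_q$. It is a nonempty Zariski open subset of a product of curves, and $q\mapsto\ell_q$ is dominant. Let $\eta_q\in H^0(\omega_\Gamma)$ be a nonzero form vanishing at the $q_i$.

Take $\xi'\in\{0,\xi\}$ and $m\in\bZ^{25}$ such that
\[
\Phi_m(q)=\cO_S(\xi')|_\Gamma\otimes\cO_\Gamma\Big(\sum m_iq_i\Big)
\]
has bidegree $(0,0)$. The same formula defines a stable line bundle on every member of $\ell_q$. We obtain a smooth rational curve $T\subset Z$, mapping isomorphically to $\ell_q$, which we call a \emph{tooth}. By Riemann--Roch on the blow-up of the base points, its class is the projection of
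\[
(1,\xi',s),\qquad s=\frac{\xi'^2}{2}+1-\sum_i\binom{m_i}{2}.
\]

\begin{lemma}\label{lem:tooth}
Suppose all $m_i$ are nonzero, and let $x=\Phi_m(q)$. Then $h^1(T_Z|_T)\le1$. The image of $H^0(T_Z|_T)\to T_xZ$ is the hyperplane $\sigma$-orthogonal to $T_xT$, and it does not contain the tangent line to $G_p\cdot x$.
\end{lemma}
\begin{proof}
The Lagrangian fibration is smooth along $T$. So $T_Z|_T$ is an extension of $T_{\bP^{26}}|_{\ell_q}$ by $\Omega_{\bP^{26}}|_{\ell_q}$, which bounds $h^1$. Pairing a section of $T_Z|_T$ with tangent vectors of $T$ by $\sigma$ gives a holomorphic one-form on $\bP^1$. Hence the image lies in the stated hyperplane.

Moving the pencil together with its base points shows that the image surjects onto $T_\Gamma|5H|$. It also contains the image of $d\Phi_m$, which is the annihilator of $\eta_q$ in $\mathrm{Lie}(G)=H^0(\omega_\Gamma)^*$. So it has dimension $51$, and its vertical part is exactly this annihilator. Finally, $\mathrm{Lie}(G_p)$ is spanned by $\Res_p$, and $\Res_p\eta_q\ne0$ because $p$ is not a base point.
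\end{proof}

The next lemma attaches a tooth of any sufficiently large degree to any handle.

\begin{lemma}\label{lem:attach}
Fix $\xi'$. Every nonempty Zariski open subset of $U$ contains a point $q^0$ with the following property. Given a Euclidean neighborhood $U'$ of $q^0$, for every $s\ll0$ there is a vector $m$ with nonzero entries, giving this value of $s$, such that $\Phi_m(U')$ contains at least five points of $A_z$ for every $z\in J$.
\end{lemma}
\begin{proof}
There are at least $10$ points on $R$ and at least $5$ on $C$. Choose $m^0\in\bZ^{25}$ with nonzero entries, with sum zero on each component, and with its first eight entries equal to $1$. Choose $m^1$ with its first eight entries zero such that $\Phi_{m^1}$ has bidegree $(0,0)$. With $e_i$ the standard basis, consider
\[
m=nm^0+m^1+\sum_{i=1}^4 t_i(e_{2i-1}-e_{2i}).
\]
Then $\sum\binom{m_i}2=P(n)+\sum t_i^2$, where $P$ is quadratic with positive leading coefficient. By the four-square theorem, every $s\ll0$ arises with $n$ large and $t_i=O(\sqrt n)$. The entries of $m$ are then nonzero.

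A bar will denote images in $\overline G=G/G_p$ or its Lie algebra. The map $U\to\overline G$ given by $q\mapsto\cO(\sum m^0_iq_i)$ is \'etale, by the computation in Lemma~\ref{lem:tooth}. Choose a second node $p'$. The function $\tau(q)=\Res_{p'}\eta_q/\Res_p\eta_q$ is nonconstant on $U$. The Lie algebra of the maximal compact subgroup of $\overline G$ spans $\mathrm{Lie}(\overline G)$ over $\bC$. So this subgroup is Zariski dense, and a nonconstant holomorphic germ is nonconstant along it. We can therefore choose $q^0$ in the given open set which maps into this subgroup and satisfies $12\tau(q^0)\notin\bZ$.

Near $q^0$ we have
\[
\Phi_m(q)=\Phi_m(q^0)\exp\psi_m(q),\qquad \psi_m(q)=\sum_i m_i\int_{q_i^0}^{q_i}\ \in H^0(\omega_\Gamma)^*.
\]
In $\overline G$, the term $nm^0$ contributes to $\Phi_m(q^0)$ an element of the compact subgroup. Since $J$ is compact, we can write $\bar z\cdot\overline\Phi_m(q^0)^{-1}=\exp v$ with $|v|=O(\sqrt n)$, uniformly in $z$. Also $\overline\psi_m/n$ converges uniformly to $\overline\psi_{m^0}$, which is a local isomorphism vanishing at $q^0$. The vector $\omega=2\pi\sqrt{-1}\,\Res_{p'}$ lies in the kernel of $\exp$. For large $n$, the equations
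\[
\overline\psi_m(q)=v+i\bar\omega,\qquad i=0,\dots,4,
\]
therefore have solutions $q^{(i)}$ within $O(n^{-1/2})$ of $q^0$, and $\Phi_m(q^{(i)})\in G_p\cdot z$.

It remains to see that these five points differ. The image of $\psi_m$ has tangent space the annihilator of $\eta_q$, which in this shrinking neighborhood tends to the annihilator of $\eta_{q^0}$. The lift of $\bar\omega$ to the latter is $2\pi\sqrt{-1}\,(\Res_{p'}-\tau(q^0)\Res_p)$. Hence the successive ratios of the five points tend uniformly to $\exp(-2\pi\sqrt{-1}\,\tau(q^0))\in\bC^*$. This is not a root of unity of order at most four.
\end{proof}

\subsection{Deforming the combs}
Fix $k\in\{1,2\}$ and $0\le e\le k$. Let $\beta\in H^2(Z,\bQ)$ be the projection of $(2k,2e\xi,2s-1)$. By \eqref{eq:coord},
\begin{equation}\label{eq:beta}
\beta=\left[2k,\;e\zeta,\;2s-1+5e+\tfrac{25}{2}k\right],
\end{equation}
and $\beta^2>0$ for $s\ll0$. Let $\Def_\beta\subset\Def$ be the smooth hypersurface on which $\beta$ is a Hodge class.

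\begin{proposition}\label{prop:deform}
For every $s\ll0$ and every $z\in J$, there is a family of $\delta$-invariant trees of rational curves in the smooth loci of the $Z_t$, parametrized by a germ smooth over $\Def_\beta$, such that:
\begin{enumerate}
\item each curve has two fixed points, one on $Y_t$ and one on $V_t$, and on the central curve the first is $z$;
\item the two evaluation maps, to $Y_t$ and $V_t$, are submersions; and
\item the two pullbacks of the symplectic form of $Z_t$ agree.
\end{enumerate}
\end{proposition}
\begin{proof}
Using Lemma~\ref{lem:attach}, attach $k$ teeth $T_i$ to $A=A_z$. Take $\xi'=\xi$ for $e$ of them and $\xi'=0$ for the others, with last coordinates adding up to $s$. A general line through $\Gamma$ is not $\delta$-invariant. So the points $q^0$ and their neighborhoods can be chosen so that the $2k$ curves $T_i$ and $\delta T_i$ lie over distinct lines. With five choices for each attaching point, we can also make them meet $A$ at distinct points. Then
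\[
K=A\cup\bigcup_i(T_i\cup\delta T_i)
\]
is an invariant nodal curve. Its class is $\beta$, because $\delta$ acts trivially on $H^2(Z)$.

We claim that the normal bundle $\cN$ of $K$ in $Z$ has $h^1(\cN)\le1$. By duality, we consider a section $\alpha$ of $\cN^*\otimes\omega_K\subset\Omega_Z|_K\otimes\omega_K$. Let $T$ be one of the $2k$ teeth, attached at $x$. By the residue theorem, the residue of $\alpha|_T$ at $x$ annihilates the hyperplane of Lemma~\ref{lem:tooth}. It also annihilates $T_xA$, since $\alpha|_A$ is conormal to $A$. So the residue is zero. Thus $\alpha|_A$ and $\alpha|_T$ lie in the duals of $H^1(T_Z|_A)$ and $H^1(T_Z|_T)$. In particular, $\alpha|_T$ is a multiple of the contraction of $\sigma$ with tangent vectors of $T$.

Suppose $\alpha|_A=0$. Choose coordinates at $x$ in which $A$ and $T$ are the first two axes, and write
\[
\alpha=\Big(a\,d(x_1x_2)+\sum_{i>2}b_i\,dx_i\Big)\otimes\frac{dx_1}{x_1},\qquad \frac{dx_1}{x_1}=-\frac{dx_2}{x_2}.
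\]
Restricting to $A$ gives $a(x)=0$. Restricting to $T$ then shows that $\alpha|_T$ annihilates $T_xA$ at $x$. But $\sigma(T_xT,T_xA)\ne0$ by Lemma~\ref{lem:tooth}, so $\alpha|_T=0$. Restriction to $A$ is therefore injective, and Lemma~\ref{lem:handle} proves the claim.

Let $\cH$ be the reduced germ at $K$ of the Douady space of $\mathcal Z$. The obstruction bound for local complete intersections gives
\[
\dim\cH\ge\chi(\cN)+21\ge h^0(\cN)+20.
\]
The map $\cH\to\Def$ lands in the $20$-dimensional manifold $\Def_\beta$, and the kernel of its differential lies in $H^0(\cN)$. So $\cH$ is smooth and submersive over $\Def_\beta$. The same holds for $\cH^\delta$, as $\delta$ acts trivially on the base.

The fixed points of $K$ are those of $A$, and they deform with the curve, which gives (1). As $(C,L)$ varies, the teeth can be deformed to keep meeting the handle, by the transversality in Lemma~\ref{lem:tooth}. On this ten-dimensional family of combs, the evaluation maps are $j(L)$ and $j(L(p))$. Both are local isomorphisms, which gives (2) after shrinking. Finally, a holomorphic two-form on a family of smooth rational curves is pulled back from the base. Applying this to each component of the general tree gives (3).
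\end{proof}

\section{Lagrangian subvarieties}\label{sec:lag}

Let $s\ll0$, and let $t\in\Def_\beta$ be very general and close to $0$. Then $Z_t$ is projective, and $\beta^\perp$ is an irreducible rational Hodge structure. The manifolds $\wt V_t$ and $\wt Y_t$ are projective, with
\[
\NS(\wt V_t)_\bQ=\langle\varphi_V(\beta)\rangle,\qquad \NS(\wt Y_t)_\bQ=\langle\varphi_Y(\beta),\rho\rangle.
\]

\subsection{The degrees}
Let $h$ be the ample generator of $\NS(\wt V_t)$. By Lemma~\ref{lem:restrict}, the family $(\wt V_t,h)$ is locally universal near $t$.

\begin{lemma}\label{lem:degrees}
The square $2d$ and divisibility $\gamma$ of $h$ are as in Table~\ref{tab}. In particular, taking $c\in\{100,101\}$ and $s\ll0$ gives all pairs $(d,\gamma)$ of Theorem~\ref{main1}, for a suitable $d_0$.
\end{lemma}

\begin{table}[h]
\centering
\caption{Polarizations obtained from the combs.}\label{tab}
\begin{tabular}{|c|c|l|l|}
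\hline
$(k,e)$ & $\gamma$ & $d$ & Congruence class of $d$\\ \hline
$(1,0)$ & $1$ & $-4s-23$ & $1\bmod4$\\
$(2,1)$ & $1$ & $-8s-4c-117$ & $3+4c\bmod8$\\
$(1,1)$ & $2$ & $-16s-16c-136$ & $8\bmod16$\\
$(2,0)$ & $2$ & $-32s-384$ & $0\bmod32$\\
$(2,2)$ & $2$ & $-32s-64c-560$ & $16\bmod32$\\ \hline
\end{tabular}
\end{table}

\begin{proof}
By \eqref{eq:coord}, \eqref{eq:beta} and Lemma~\ref{lem:restrict}, as a Mukai vector orthogonal to $(0,2H,-3)$,
\[
\varphi_V(\beta)=(8k,\;\pm2e\zeta-6kH,\;2s-1+5e+17k).
\]
Its first coordinate is a power of $2$.
\begin{itemize}
\item[\bf Case 1:] $k+e$ is odd. The vector is divisible by $2$, and after dividing, the coefficient of $H$ in the basis $H,\xi$ is odd. So $h=\varphi_V(\beta)/2$ and $2d=\beta^2$. Here $d$ is odd, which forces $\gamma=1$.
\item[\bf Case 2:] $k+e$ is even. The vector is congruent to $(0,0,\pm1)$ modulo $4$. So $h=\varphi_V(\beta)$ and $2d=4\beta^2$. Every integral vector orthogonal to $(0,2H,-3)$ has even first coordinate, and $(2,-3\xi,0)$ is such a vector. Hence $\gamma=2$.
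\end{itemize}
The values of $d$ follow from \eqref{eq:beta} and $\zeta^2=-8c-2$.
\end{proof}

\subsection{Moving a Lagrangian subvariety of the O'Grady tenfold}
The subvariety of Proposition~\ref{prop:seed} lies over the singular locus of $Z_t$, where we have no control of the rational curves. We use the second divisor class to replace it. Continue to write $f\in H^2(\wt Y_t,\bZ)$ for the parallel transport of $f$.

\begin{proposition}\label{prop:move}
If $3d$ is a square, then $\wt Y_t$ is covered by Lagrangian subvarieties. Otherwise, $\wt Y_t$ contains a Lagrangian subvariety $\Lambda$ with $\int_\Lambda f^5\ne0$.
\end{proposition}
\begin{proof}
Over $\bQ$, the form on $\NS(\wt Y_t)$ is $\langle2d\rangle\oplus\langle-24\rangle$. It represents zero exactly when $3d$ is a square, and then Theorem~\ref{thm:MO} gives the first statement.

Otherwise, Pell's equation gives an isometry of $\NS(\wt Y_t)$ of infinite order, with irrational eigenlines. A power of it extends to a Hodge isometry $\phi$ of $H^2(\wt Y_t,\bZ)$ that is trivial on the transcendental lattice. The monodromy group has finite index in the isometry group, so we may assume that $\phi$ is a monodromy operator.

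Let $\Lambda_0$ be given by Proposition~\ref{prop:seed}. The transcendental Hodge structure is irreducible, so it restricts to zero on a resolution of $\Lambda_0$. Thus $\int_{\Lambda_0}x^5$ depends only on the projection of $x$ to $\NS_\bQ$. There it is a binary quintic, which is nonzero because it is positive on ample classes. The projection of $f$ is nonzero, since $(f,\varphi_Y(\beta))=8k$. Its images under powers of $\phi$ span infinitely many lines. Replacing $\phi$ by a power, we may assume $\int_{\Lambda_0}(\phi^{-1}f)^5\ne0$.

By the global Torelli theorem \cite{Ver13, Mar11}, two markings of $\wt Y_t$ differing by $\phi$ give equal or inseparable points of the marked moduli space. By \cite[Theorem 4.3]{Huy99} and its proof, there is then an effective cycle $\Xi\subset\wt Y_t\times\wt Y_t$, a limit of graphs of isomorphisms, which induces a ring automorphism of the cohomology extending $\phi$. Since $\phi$ fixes $\sigma$, the class $[\Xi]\cup(\mathrm{pr}_1^*\sigma-\mathrm{pr}_2^*\sigma)$ vanishes. So the components of $\Xi$ are isotropic for $\mathrm{pr}_1^*\sigma-\mathrm{pr}_2^*\sigma$.

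The class $\Xi_*[\Lambda_0]$ is supported on $\mathrm{pr}_2(\Xi\cap\mathrm{pr}_1^{-1}\Lambda_0)$, which is therefore isotropic. So this class is a linear combination of classes of Lagrangian subvarieties. It pairs nontrivially with $f^5$, and hence one of them does too.
\end{proof}

\subsection{Transfer to K3$^{[5]}$-type}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
Choose $c,k,e,s$ as in Lemma~\ref{lem:degrees}. As $z$ runs through $J$, the evaluation maps of Proposition~\ref{prop:deform} cover an open neighborhood $\Omega$ of $J$ in the total space of the family $\wt Y_t$ over $\Def_\beta$. Now $J$ is a smooth fiber of $\wt M_0\to|2H|$, so its class is $f^5$. Transporting it by a differentiable trivialization, we see that for $t$ close to $0$ the class $f^5$ is represented by a compact submanifold of $\Omega_t=\Omega\cap\wt Y_t$. Fix a very general such $t$.

Since $Z_t$ is projective, the germs in Proposition~\ref{prop:deform} give open subsets of algebraic varieties parametrizing invariant curves with two marked fixed points. So every point of $\Omega_t$ lies in the image of a smooth algebraic variety $P$ with smooth morphisms
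\[
\wt Y_t\xleftarrow{\ \epsilon_0\ }P\xrightarrow{\ \epsilon_1\ }\wt V_t,\qquad\epsilon_0^*\sigma=\epsilon_1^*\sigma.
\]
The kernels of $d\epsilon_0$ and $d\epsilon_1$ both equal the kernel of this two-form. Hence the image of $P$ in $\wt Y_t\times\wt V_t$ has dimension ten, and locally on $P$ it is the graph of a symplectic isomorphism. This is the correspondence of Theorem~\ref{main2} for $\wt V_t$. Such correspondences lie in countably many algebraic families, and one of these families must dominate the moduli space. Theorem~\ref{main2} follows.

If a Lagrangian subvariety $\Lambda\subset\wt Y_t$ meets the image of $\epsilon_0$, then the components of the closure of $\epsilon_1(\epsilon_0^{-1}\Lambda)$ are Lagrangian subvarieties of $\wt V_t$. When $3d$ is not a square, Proposition~\ref{prop:move} gives $\Lambda$ with $\int_\Lambda f^5\neq0$, and such a subvariety must meet $\Omega_t$. When $3d$ is a square, Lagrangian subvarieties cover $\wt Y_t$. Their transforms cover a nonempty open subset of $\wt V_t$, so a complete family of Lagrangian cycles covers $\wt V_t$. Lemma~\ref{lem:spread} now gives Theorem~\ref{main1}.
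\end{proof}

The parity conditions enter because the teeth are attached in pairs exchanged by $\delta$, so that $\beta$ is always congruent to $f$ modulo twice an integral curve class. To reach other degrees, one could try invariant curves ending in the singular locus of $Z$. It would also be useful to know whether the correspondence of Theorem~\ref{main2} respects rational equivalence of points, as this would relate Voisin's conjecture for $X$ and $X'$.

\end{document}
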